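\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{ex}{Example}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\N{\mathbb N}
\newcommand\Z{\mathbb Z}
\newcommand\VV{\mathbb V}
\newcommand\K{\mathcal K}
\newcommand\V{\mathcal V}
\newcommand\Or{\mathcal O}
\newcommand\E{\mathcal E}
\newcommand\la{\langle}
\newcommand\ra{\rangle}

\begin{document}

\title[Singular hypersurfaces and superintegrable systems]{Singular hypersurfaces and the classification of second-order superintegrable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify all second-order maximally superintegrable systems, proper or conformal, on conformally flat Riemannian manifolds of dimension $n\geq3$. We assume neither non-degeneracy, nor irreducibility, nor separability. There are three explicit families, assembled from mutually orthogonal lines and planes in Minkowski or Euclidean space.

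Equivalently, we determine all conformally flat metrics whose geodesic flow has $2n-1$ independent quadratic integrals, extending Koenigs' classification from surfaces to every dimension. In particular we obtain all second-order superintegrable potentials on Euclidean and hyperbolic space. The proof continues the potential to the complex quadric and shows that it can be singular only along hyperplane sections.
\end{abstract}

\maketitle

\section{Introduction}

This paper solves the classification problem for second-order maximally superintegrable systems in conformally flat Riemannian geometry of dimension at least three. Precise definitions follow in Sections~\ref{sec:prelim} and~\ref{sec:main}. Here we describe the background and outline the results.

A natural Hamiltonian in $n$ degrees of freedom is \emph{second-order superintegrable} if it has $2n-1$ functionally independent integrals that are quadratic in the momenta. The Kepler problem and the isotropic oscillator are the prototypes. If the integrals are only required to be conserved at zero energy, the system is called \emph{conformally} superintegrable. By the Maupertuis principle, a conformal system is the same thing as a metric with superintegrable geodesic flow.

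For surfaces, the classification goes back to Koenigs \cite{Koe}. In dimension three, Evans \cite{Eva} listed five Euclidean potentials by means of separation of variables, and this list is known to be incomplete \cite{MT}. The structure theory of Kalnins, Kress and Miller \cite{KKM} led to the classification of the \emph{non-degenerate} conformally flat systems in dimension three \cite{CK}. These are the systems whose potential belongs to an $(n+2)$-parameter family. In higher dimensions, Kress, Sch\"obel and Vollmer \cite{KSV1,KSV2} encode the \emph{abundant} non-degenerate systems in a structure tensor, and prove that they are conformally flat. Cort\'es and Vollmer \cite{CV} realise abundant systems as affine hypersurfaces, and Vollmer \cite{Vol} constructs them from Frobenius algebras.

This theory does not reach degenerate systems, which are left open in \cite{CV}, although the Kepler problem is one of them. Even for $n=3$ there are only partial results \cite{EM,BKM,FH}; see \cite{NV} for $(n+1)$-parameter potentials. The result closest to ours is due to Goodwin, Gover and Kress \cite{GGK}. In every dimension they determine the superintegrable potentials which are functions of the quotient of two Einstein scales spanning a non-degenerate plane. Their potentials are among our building blocks.
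\medskip

We now indicate the answer. Call
\[
 \frac{a}{y^2}\quad\text{on a line},\qquad
 \frac{a}{y^2}+\frac{b\,x}{y^2\sqrt{x^2+y^2}}\quad\text{on a plane}
\]
a \emph{block}. We prove that every system is an orthogonal sum of blocks in one of three ways (Theorems~\ref{thm:exist} and~\ref{thm:class}). In the first, the blocks fill the ambient Minkowski space $\R^{n+1,1}$ of the conformal sphere. This family contains the generic system on the sphere and the Kepler problems. In the second, the blocks fill $\R^n$ and a linear potential is added. In the third, the blocks fill $\R^n$ and an anisotropic oscillator is added, whose frequencies are determined by resonances $\nu_i=\nu_j$, $\nu_k=2\nu_i$ and $\nu_k=\nu_i+\nu_j$.

A single potential offers no structure tensor to work with, and our method is global instead. Superintegrability forces irreducibility, so the compatible potentials form a local system on the complex quadric $Q^n$, away from certain singular hypersurfaces. We show that these are hyperplane sections, and recover the potentials from their singularities (Theorem~\ref{thm:structure}). The obstructions come from periods along complex trajectories. This idea is Ziglin's \cite{Zig}; for its application to superintegrable homogeneous potentials see \cite{MPY}. The link between poles of a potential and reflection symmetry of its integrals is familiar from Calogero--Moser systems \cite{Tan}.

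We treat classical systems only. We make no claim about indefinite or complex metrics, or about metrics that are not conformally flat.
\medskip

Section~\ref{sec:prelim} fixes notation and collects the facts that we quote. Section~\ref{sec:main} states the classification and constructs the integrals. Section~\ref{sec:obstr} develops the obstructions, and Section~\ref{sec:sing} applies them to the singular hypersurfaces. One step needs a different argument for $n=3$, given in Section~\ref{sec:3D}. The proofs are completed in Section~\ref{sec:proof}, and Section~\ref{sec:ex} contains applications and examples.

\section{Preliminaries}\label{sec:prelim}

Throughout, $n\geq3$ and $\N=\{0,1,2,\dots\}$.

\subsection{Conformal integrals}

Let $g=\Omega^2dx^2$ in local coordinates. The zero locus of the Hamiltonian $g^{-1}(p,p)+U$ is $|p|^2=V$, where $V=-\Omega^2U$. We call $V$ the \emph{potential}. Its \emph{trajectories} are the solutions of
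\[
 \dot x=p,\qquad \dot p=\tfrac12\nabla V,\qquad |p|^2=V,
\]
that is, the geodesics of $V\,dx^2$. A function $F=K(p,p)-W$ is constant along them precisely if, for some $1$-form $\rho$,
\begin{equation}\label{eq:BD}
 (\partial_pK)(p,p)=\rho(p)\,|p|^2,\qquad dW=K\,dV+V\rho .
\end{equation}
Here $\partial_p=\sum p_i\partial/\partial x_i$. The first equation says that $K$ is a conformal Killing tensor. We call $V$ and $K$ \emph{compatible} if $K\,dV+V\rho$ is closed. Replacing $(K,\rho,W)$ by $(K+f\,dx^2,\rho+df,W+fV)$ does not change $F$ on the zero locus, so we regard $K$ modulo multiples of the metric. Compatibility is linear in $V$, and the sign of $V$ is immaterial.

\begin{defn}
A smooth potential $V>0$, or its negative, is \emph{superintegrable} if it has $2n-2$ such integrals that are functionally independent on a dense subset of the zero locus.
\end{defn}

If $g^{-1}(p,p)+U$ is second-order superintegrable in the proper sense, then locally $\Omega^2(E-U)$ is superintegrable for generic $E$. Its tensors are compatible with $\Omega^2$ as well.

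\subsection{The complex quadric}

Let $\VV=\R^{n+1,1}$, and let $Q$ be the quadric $|X|^2=0$ in the projective space of $\VV\otimes\C$. Its real points form the conformal sphere $S^n$. A \emph{chart} identifies $Q\setminus\{\la\ell,X\ra=0\}$ with $\C^n$, where the null vector $\ell$ is the point at infinity. Potentials are functions of $X$, homogeneous of degree $-2$. We identify a vector $\sigma$ with the function $\la\sigma,X\ra$. The metric $\sigma^{-2}dx^2$ has constant curvature.

A hypersurface in $Q$ is \emph{null} if its normal is null. It is then ruled by null lines, its \emph{generators}. For null $\ell$, the hypersurface $\Sigma_\ell=\{\ell=0\}$ is the \emph{cone} with vertex $\ell$. Two distinct real vertices are never orthogonal, and neither are a non-real vertex and its conjugate.

The null lines with a choice of momentum form the variety $\Or$ of bivectors $X\wedge P$ that span totally null planes. It has dimension $2n-2$. Conformal Killing tensors of rank $l$ are the homogeneous polynomials of degree $l$ on $\Or$ \cite{Eas}. We write $L_{\sigma\tau}$ for the conformal Killing field $\sigma\wedge\tau$, and $L_B$ for the rotation of a non-degenerate plane $B$.

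\begin{lem}\label{lem:algebra}
Let $K$ be a conformal Killing tensor of rank two.
\begin{enumerate}[label=(\roman*)]
\item Suppose that $\sigma$ is not null and that the normal of $\{\sigma=0\}$ is an eigenvector of $K$ along this hypersurface. Then $K$ is invariant under the reflection in $\sigma$. Every invariant $K$ is a quadratic form in the Killing fields of $\sigma^{-2}dx^2$, and so is compatible with $\sigma^{-2}$.
\item In a chart write $K=K_0+\dots+K_4$, with $K_j$ of degree $j$ in $x$. Then $K_0$ and $K_1$ are Euclidean Killing tensors, and
\[
 K_2=R+(x\cdot p)(\phi x\cdot p),
\]
with $R$ quadratic in the rotations and $\phi$ skew-symmetric. Inversion exchanges $K_j$ and $K_{4-j}$.
\item If the normal of the cone $|x|^2=0$ is an eigenvector along it, then $K_0=0$ and $K_1=(x\cdot p)(\zeta\cdot p)$ for some vector $\zeta$. Moreover $K$ vanishes to second order along the generators, as a function on $\Or$, precisely if $\zeta=0$.
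\end{enumerate}
\end{lem}
\begin{proof}
(i) The odd part of $K$ vanishes on $\{\sigma=0\}$. It is constant along null lines, so it is zero. An even tensor is a quadratic form in $\mathfrak{so}(\sigma^\perp)$ plus a combination of products $L_{\sigma a}L_{\sigma b}$. On $\Or$, such a product is a multiple of $\sum_cL_{ca}L_{cb}$, summed over an orthonormal basis of $\sigma^\perp$.

(ii) Expand $K$ in translations, rotations, the dilation and special conformal fields, and use the relations $(X\wedge P)^2=0$ and $(X\wedge P)\wedge(X\wedge P)=0$.

(iii) Evaluate the condition at $x=tp$ with $p$ null. Order $t^0$ gives $K_0=0$. Order $t$, combined with the first equation of \eqref{eq:BD}, gives $K_1(x)(p,p)=0$ for all $x\perp p$. The last statement follows by expanding $K$ at the vertex.
\end{proof}

\subsection{Quoted facts}

\begin{enumerate}[label=(F\arabic*),leftmargin=*]
\item\label{F:umb} A totally umbilic hypersurface of $Q$ is a hyperplane section, provided that it is non-null or that $n\geq4$.
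\item\label{F:growth} If a graded subalgebra of a finitely generated graded domain has transcendence degree $r$, then its part of degree $\leq m$ has dimension $O(m^r)$ \cite{KK}.
\item\label{F:HTS} (Hukuhara--Turrittin--Sibuya; see \cite{Mal,Sab}.) Let an integrable connection be meromorphic along a divisor $r=0$. Near a general point of the divisor there are two possibilities. Either all horizontal sections are finite sums of terms $r^d(\log r)^jf$ with $f$ holomorphic, and the connection is \emph{regular}. Or on every small sector some section has an asymptotic expansion $e^qr^d(\log r)^j(f+\dots)$ in fractional powers of $r$, where $q=q_0r^{-m}+\dots$ with $m>0$ and $q_0\neq0$.
\item\label{F:Zig} (Ziglin's lemma \cite{Zig}.) Given $N$ functionally independent holomorphic functions of $(t,w)$ near $w=0$, there are $N$ polynomials in them whose terms of lowest order in $w$ are functionally independent.
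\item\label{F:cone} The tangent hyperplanes at smooth points of the reduced tangent cone of a hypersurface germ are limits of tangent hyperplanes of the germ \cite{LT}.
\item\label{F:Poch} The integral of $t^a(1-t)^b$ over the Pochhammer loop, the commutator of the loops around $0$ and $1$, is a non-zero multiple of $1/\Gamma(-a)\Gamma(-b)\Gamma(a+b+2)$.
\end{enumerate}

\section{The classification}\label{sec:main}

\begin{defn}
A \emph{block} in $\VV$ or $\R^n$ is a non-degenerate subspace $B$ with a function $V_B$ on it, of one of three kinds. Here $a,b$ are arbitrary constants.
\begin{enumerate}[label=(\roman*)]
\item A \emph{free line}, with $V_B=0$.
\item A \emph{centrifugal line} $B=\R\sigma$, with $V_B=a\sigma^{-2}$.
\item A \emph{Coulomb plane}, with a distinguished non-zero vector $\sigma\in B$ and
\[
 V_B=a\sigma^{-2}+b\,\Phi_B,\qquad \Phi_B=\frac{\sigma^\perp}{\sigma^2\sqrt{|q_B|}} .
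\]
Here $q_B$ is the quadratic form of $B$, and $\sigma^\perp\in B$ is a non-zero vector orthogonal to~$\sigma$.
\end{enumerate}
We also allow a Lorentzian plane in $\VV$ to be split into two orthogonal, complex conjugate centrifugal lines with conjugate coefficients.
\end{defn}

In (iii) the vector $\sigma$ may be null. In a chart with $\sigma$ at infinity, $V_B$ is then the Kepler potential $a+b/|x|$.

\begin{defn}\label{def:families}
We define three families of potentials. In each, the indicated space is an orthogonal sum of blocks $B_i$, and $x_i$ denotes the component in $B_i$.
\begin{enumerate}[label=(\Roman*)]
\item $\VV=\bigoplus B_i$ and $V=\sum V_{B_i}$. If there is a Coulomb plane, there must be a free line.
\item $\R^n=\bigoplus B_i$ and $V=c+bz+\sum V_{B_i}$. Here $z$ is the coordinate of a free line, and $b=0$ if there is none.
\item $\R^n=\bigoplus B_i$ and $V=c+\omega\sum\nu_i^2|x_i|^2+\sum V_{B_i}$, with $\omega\neq0$ and positive integers~$\nu_i$. Each Coulomb plane must have the same frequency $\nu_i$ as some free line. Moreover, those of the relations
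\begin{equation}\label{eq:res}
 \nu_i=\nu_j,\qquad \nu_k=2\nu_i\ \ (B_k\text{ free}),\qquad \nu_k=\nu_i+\nu_j\ \ (B_i,B_j,B_k\text{ free})
\end{equation}
which hold must determine the vector $(\nu_i)$ up to a common factor.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:exist}
Every potential in the families \textup{(I)--(III)} is superintegrable where it is smooth and non-zero. The integrals can be chosen so that their leading terms are independent on~$\Or$.
\end{thm}

\begin{thm}\label{thm:class}
Let $V$ be a superintegrable potential on an open subset of $\R^n$, $n\geq3$. Near each point of a dense open subset, and up to a M\"obius transformation, $V$ belongs to one of the families \textup{(I)--(III)}.
\end{thm}

Theorem~\ref{thm:class} rests on the following description of all potentials that share the integrals of a given one.

\begin{thm}\label{thm:structure}
Let $\K$ be the real span of the conformal Killing tensors of a superintegrable potential, and let $\V$ be the space of complex potentials compatible with all of $\K$. Then $\V$ is spanned by potentials $\sigma^{-2}$, by potentials $\Phi_B$, and by polynomials of degree at most two. Polynomials occur only if $\sigma^{-2}\in\V$ for a real null $\sigma$, and they refer to a chart with $\sigma$ at infinity.
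\end{thm}

\subsection{Proof of Theorem~\ref{thm:exist}}\label{sec:exist}

In family (I) we work on $T^*\VV$, as in \cite{KKMP}. The solutions of $\ddot X=\frac12\nabla V$ with $|X|^2=X\cdot P=|P|^2-V=0$, where $P=\dot X$, project to the trajectories. A conserved function descends if it is invariant under $(X,P)\mapsto(sX,s^{-1}P+s'X)$.

In all three families, the blocks then move independently by $\ddot x_i=\frac12\nabla V_{B_i}+\omega_ix_i$. Here $\omega_i=\omega\nu_i^2$ in (III) and $\omega_i=0$ otherwise; in (II) the coordinate $z$ has constant acceleration. The energy $H_i$ of each block is conserved. We use four further constructions.

(a) Since $V_{B_i}$ has degree $-2$, the function $q_i=|x_i|^2$ satisfies $\dddot q=4\omega_i\dot q$. For two solutions of this equation,
\[
 [q,\tilde q]=q\ddot{\tilde q}+\ddot q\tilde q-\dot q\dot{\tilde q}-4\omega_iq\tilde q
\]
is conserved. So $[q_i,q_j]$ is a quadratic integral whenever $\omega_i=\omega_j$.

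(b) The same formula gives a quadratic integral $[q_i,z]$ if $z$ is a free coordinate with twice the frequency of $B_i$. It also does so for the coordinate $z$ in (II) and any other block $B_i$.

(c) For free lines with $\nu_3=\nu_1+\nu_2$, differentiation shows that
\begin{equation}\label{eq:triple}
 \nu_1x_1p_2p_3+\nu_2x_2p_1p_3-\nu_3x_3p_1p_2-\omega\nu_1\nu_2\nu_3\,x_1x_2x_3
\end{equation}
is conserved.

(d) On a Coulomb plane $B_i$ put $\eta=\sigma L_{B_i}$. In polar coordinates with $\sigma=r\sin\theta$ we have $V_{B_i}=U(\theta)/r^2$, where $U=(a+b\cos\theta)/\sin^2\theta$, and
\[
 \ddot\eta-\omega_i\eta=r^{-3}L_{B_i}\bigl(\tfrac12U''\sin\theta+\tfrac32U'\cos\theta-U\sin\theta\bigr)=0 .
\]
This extends to Lorentzian planes by complexification, and to null $\sigma$ by continuity. Hence $\eta\dot z-\dot\eta z$ is a quadratic integral for every free coordinate $z$ of the same frequency. If $z=\la\zeta,X\ra$, its leading term is $\pm L_{B_i}L_{\sigma\zeta}$. In (II), $\dot\eta$ itself is a quadratic integral.

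In (I), the integrals $[q_i,q_j]$ and $\eta\dot z-\dot\eta z$ have the required invariance, and the conjugate lines are handled by taking real and imaginary parts.

It remains to show that the leading terms determine a general point of $\Or$ up to finitely many choices. Put $\mu_i=(|x_i|^2,\,x_i\cdot p_i,\,|p_i|^2)$. The vector $\mu_i$ determines $(x_i,p_i)$ up to $O(B_i)$. The rotation of a Coulomb plane is then fixed, up to finitely many choices, by its integral (d). So it suffices to recover the $\mu_i$.

In (I), the leading terms of the $[q_i,q_j]$ form the Gram matrix of the $\mu_i$ for the $SL_2$-invariant form on $\C^3$. It determines them up to sign and the action of $SL_2$, which does not change $X\wedge P$.

In (II) and (III), the leading terms of $H_i$ and $[q_i,q_i]$ reduce $\mu_i$ to the unknown $t_i=x_i\cdot p_i/|p_i|^2$. The integrals (a), (b) and (c) then determine $(t_i-t_j)^2$, $t_k-t_i$ and $\nu_1t_1+\nu_2t_2-\nu_3t_3$, respectively. In (III) this says that the left-hand minus the right-hand side of each valid relation \eqref{eq:res} is known, up to sign, for the vector $(\nu_it_i)$. In both families the $t_i$ are therefore determined up to a common shift, which is the motion along the null line. \qed

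\section{Obstructions to superintegrability}\label{sec:obstr}

From now on $\K$ and $\V$ are as in Theorem~\ref{thm:structure}.

\subsection{Irreducibility and continuation}

\begin{lem}\label{lem:irr}
At a general point, only the scalar symmetric endomorphisms commute with all $K\in\K$.
\end{lem}
\begin{proof}
Otherwise, since the metric is definite, there is a smooth field of orthogonal involutions $\iota\neq\pm1$ on some open set that commutes with $\K$. The map $(x,p)\mapsto(x,\iota p)$ preserves the zero locus and all the integrals. It therefore preserves the common kernel of their differentials, which is the direction of the trajectories. Projecting to the base gives $\iota p\parallel p$ for general $p$, a contradiction.
\end{proof}

The principal part of the compatibility equation is $[K,\nabla^2V]$. As in \cite{KSV1,KSV2}, Lemma~\ref{lem:irr} lets us solve for the trace-free Hessian of $V$, and one further differentiation closes the system. Its coefficients are rational. Hence the compatible potentials are analytic off an algebraic hypersurface, and $\V$ is a local system of rank at most $n+2$ on a Zariski open subset of $Q$. It comes from a rational integrable connection and is stable under complex conjugation. A general element of each stalk has $2n-2$ independent integrals.

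An irreducible hypersurface $\Sigma\subset Q$ is \emph{singular} if some element of $\V$ does not extend holomorphically across its general point. There are finitely many. By Hartogs' theorem, the potentials continue along all paths that avoid them. We call a loop \emph{contractible} if it is so in the complement of the singular hypersurfaces.

\begin{lem}\label{lem:eigen}
Along a singular hypersurface, the normal is an eigenvector of every $K\in\K$.
\end{lem}
\begin{proof}
The principal symbol of the compatibility equation is $\xi\wedge K\xi$. If it is non-zero on the normal, the hypersurface is non-characteristic for one component of the equation. All solutions then extend across it by Zerner's theorem \cite[Theorem~9.4.7]{Hor}.
\end{proof}

\subsection{Limits}

Second-order superintegrability need not survive a limit, so we use a weaker property that does. For a holomorphic potential $V$, let $\mathcal R_m(V)$ be the space of integrals on the zero locus that are polynomial of degree $\leq m$ in $p$. We call $V$ \emph{admissible} if
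\[
 \dim\mathcal R_{2m}(V)\geq\binom{m+2n-2}{m}\qquad\text{for all }m .
\]
This property is invariant under complex conformal maps and under constant multiples. By a \emph{limit of $\V$} we mean a locally uniform limit of functions $x\mapsto V_\delta(x_\delta+\delta x)$ with $V_\delta\in\V$, where $\delta$ tends to $0$ or $\infty$.

\begin{lem}\label{lem:adm}
All elements and all limits of $\V$ are admissible. An admissible potential has $2n-2$ functionally independent polynomial integrals.
\end{lem}
\begin{proof}
Write an element of $\mathcal R_m(V)$ as $\sum G_j$, with $G_j$ a trace-free tensor of rank $j$. Conservation expresses the conformal Killing operator applied to $G_j$ through the higher terms and $V$. That operator is of finite type. So the integrals are the parallel sections of a linear connection whose coefficients are polynomial in the derivatives of $V$. They continue wherever $V$ does, and $\dim\mathcal R_m(V)$ cannot drop in a locally uniform limit. A general element of $\V$ is admissible, as we see by counting polynomials in its $2n-2$ integrals. This proves the first claim.

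The leading terms of the integrals form a graded subalgebra of $\C[\Or]$. For admissible $V$ it has transcendence degree $2n-2$, by \ref{F:growth}. Integrals with independent leading terms are independent.
\end{proof}

\begin{lem}\label{lem:free}
Let $V$ be admissible and independent of $x_n$. Suppose that $\nabla V$ is tangent to the $x_1$-axis along this axis, and put $\varphi(r)=V(r,0,\dots,0)$. Then $\varphi$ has no non-degenerate critical point, and $\varphi\neq e^r$. If $\varphi=r^d$ with $d\in\C\setminus\{0\}$, then
\begin{equation}\label{eq:degrees}
 1/d\in\{1,2,3,\dots\}\cup\{-\tfrac12,-\tfrac32,-\tfrac52,\dots\}.
\end{equation}
\end{lem}
\begin{proof}
We show that $T=\int dr/\sqrt{\varphi-c}$ vanishes along every path joining two simple zeros of $\varphi-c$, where $c\neq0$.

Consider the trajectory in the $(x_1,x_n)$-plane with $p_n^2=c$ that runs along this path and back. On a transversal $x_1=\mathrm{const}$ use coordinates $(x_n,w)$, where $w$ collects the remaining variables and vanishes on the trajectory. The return map is $(x_n,w)\mapsto(x_n+\tau(w),h(w))$, with $h(0)=0$ and $\tau(0)=\pm2\sqrt c\,T$. It preserves every polynomial integral.

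The derivation $\partial/\partial x_n$ is nilpotent on leading terms, hence on $\mathcal R_m(V)$. So the integrals are polynomial in $x_n$. By \ref{F:Zig}, the affine map $(x_n,w)\mapsto(x_n+\tau(0),h'(0)w)$ has $2n-2$ independent polynomial invariants. The field $\C(x_n,w)$ is finite over them, so the map has finite order. Thus $T=0$.

Near a non-degenerate critical point, $T$ tends to a non-zero multiple of $(\varphi'')^{-1/2}$. For $\varphi=r^d$ take $c=1$ and $r=e^{i\theta/d}$ with $0\leq\theta\leq2\pi$. Then $T$ is a non-zero multiple of
\[
 \int_0^{2\pi}e^{i\theta/d}(e^{i\theta}-1)^{-1/2}d\theta ,
\]
which is a non-zero multiple of $1/\Gamma(1-\frac1d)\Gamma(\frac12+\frac1d)$. For $\varphi=e^r$ the same integral appears with $1/d$ replaced by $0$.
\end{proof}

\begin{lem}\label{lem:regular}
Let $\E$ be either a non-null hypersurface, or the exceptional divisor obtained by blowing up the complexification of a real analytic submanifold of $S^n$ of codimension at least two. Then $\V$ is regular along $\E$.
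\end{lem}
\begin{proof}
Otherwise take $V\in\V$ as in \ref{F:HTS}, and points $x_\delta$ at $r=\delta$ approaching a general point of $\E$. Then $V(x_\delta+\delta^{m+1}x)/V(x_\delta)$ tends to $e^{\xi\cdot x}$ with $\xi\neq0$. If $\xi$ is not null, this contradicts Lemma~\ref{lem:free}. In the first case $\xi$ is normal to $\E$, so we are done.

In the second case we can take $x_\delta$ real. Then $e^{\xi\cdot x}+e^{\bar\xi\cdot x}$ is a limit of $\V$ too. For null $\xi$ it equals $2e^{x_1}\cos x_2$ after a similarity, and again Lemma~\ref{lem:free} applies.
\end{proof}

\begin{lem}\label{lem:poly}
Let $P$ be a real homogeneous polynomial of degree $d\geq3$ whose maximum on the unit sphere is $1$. Then $P-1$ is not admissible.
\end{lem}
\begin{proof}
Suppose that it is. Its integrals are polynomial in $x$ as well, because solutions of the inhomogeneous conformal Killing equation with polynomial right-hand side are polynomial. The zero locus $Z=\{|p|^2=P-1\}$ is a rational variety. The field $\mathbb F$ of rational integrals on it has transcendence degree $2n-2$.

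Let $\vartheta=p\,dx$. The form $d\vartheta$ is closed and the trajectories span its kernel, so it is a $2$-form over $\mathbb F$. The function field of a hypersurface $x_1=\mathrm{const}$ in $Z$ is a finite extension of $\mathbb F$. Restrict $\vartheta$ to this hypersurface, and let $\alpha$ be its trace over $\mathbb F$ divided by the degree. Then $d\alpha=d\vartheta$, and $\alpha$ vanishes along the trajectories. A closed rational $1$-form on a rational variety is elementary, so
\[
 \vartheta-\alpha=df_0+\sum c_j\,d\log f_j
\]
with rational functions $f_j$ and constants $c_j$.

We may assume that the maximum is attained on the $x_1$-axis. There is then a trajectory in this axis, with $\vartheta=\sqrt{r^d-1}\,dr$ for $r=x_1$. Approach it by an algebraic family of general trajectories with a parameter $s\to0$, each parametrised by $r$. Expand the $f_j$ in Laurent series in $s$. The coefficients are algebraic functions of $r$. The terms of order $s^0$ show that $\int\sqrt{r^d-1}\,dr$ is elementary. By Chebyshev's theorem on binomial integrals, this is false for $d\geq3$.
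\end{proof}

\subsection{Periods}

\begin{lem}\label{lem:period}
Let $V_0\in\V$, and let $\gamma$ be a contractible loop in a complex trajectory of $V_0$ along which the trajectories of $V_0$ have trivial holonomy. For every $V\in\V$, the period $\oint_\gamma V\,dt$ does not change when $\gamma$ is deformed through loops in trajectories of $V_0$. If $V_0=0$, so that the trajectories are the null lines, the period is zero.
\end{lem}
\begin{proof}
By linearity we may take $V$ general. The integrals $F_\epsilon$ of $V_0+\epsilon V$ are then independent for general $\epsilon$, and they are single-valued along $\gamma$. So they are preserved by the holonomy $h_\epsilon=\mathrm{id}+\epsilon\xi+\dots$ of the perturbed trajectories. By the first variation of the action, $\xi$ is a constant multiple of the Hamiltonian vector field of the period.

Each coefficient of the $k$-th iterate of $h_\epsilon$ is polynomial in $k$. Differentiating at $k=0$ gives a formal vector field $\epsilon\xi+\dots$ that annihilates all $F_\epsilon$. Their Jacobian is a non-zero power series in $\epsilon$, so this field is zero and $\xi=0$. For $V_0=0$ the period is also homogeneous of degree $-1$ in $p$, hence zero.
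\end{proof}

The holonomy condition holds if $V_0$ is holomorphic on a disc in the trajectory that contains $\gamma$. Suppose that a trajectory is nearly tangent to a singular hypersurface and meets it in two nearby points. The figure-eight loop and the Pochhammer loop around these points are both contractible.

\begin{lem}\label{lem:beta}
Let $V_*$ be a limit of $\V$ that is independent of $x_n$. On a non-degenerate plane orthogonal to the $x_n$-axis, with null coordinates $u,w$, let
\[
 V_*=\sum c_au^aw^b,\qquad a+b=d,
\]
be a Laurent series in $u/w$, with $a$ running through one class modulo $\Z$. Suppose that, for an open set of lines in the plane, the Pochhammer loop around the zeros of $u$ and $w$ is a limit of contractible loops. Then $c_a=0$ unless $a\in\N$, $b\in\N$ or $d\in-2-\N$.
\end{lem}
\begin{proof}
Each of these lines lifts to a null line by a suitable choice of $p_n$. So its period vanishes by Lemma~\ref{lem:period}. By \ref{F:Poch}, the term $u^aw^b$ contributes a non-zero multiple of
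\[
 \frac{(\dot uw-\dot wu)^{d+1}\,\dot u^{-b-1}\,\dot w^{-a-1}}{\Gamma(-a)\Gamma(-b)\Gamma(d+2)} .
\]
The terms are distinguished by their dependence on $\dot u/\dot w$.
\end{proof}

\section{The singular hypersurfaces}\label{sec:sing}

We call $\sigma\neq0$ a \emph{scale} if $\sigma^{-2}\in\V$, and we identify proportional scales. If the scale is not null, we call $\{\sigma=0\}$ a \emph{mirror}. By Lemmas~\ref{lem:eigen} and~\ref{lem:algebra}, the reflection in a mirror fixes every $K\in\K$. It therefore preserves $\V$.

\subsection{Non-null hypersurfaces}

\begin{prop}\label{prop:mirror}
Every non-null singular hypersurface is a mirror $\{\sigma=0\}$. Near its general point, each $V\in\V$ is a constant multiple of $\sigma^{-2}$ plus a holomorphic function.
\end{prop}
\begin{proof}
Let $z=0$ be a local equation of the hypersurface $\Sigma$. By Lemma~\ref{lem:regular}, an element of a generalised eigenspace of the local monodromy has a leading term $z^s(\log z)^jv$. Then $z^s$ is a limit of $\V$. By \eqref{eq:degrees}, $s=-2$ or $s>-1$, and the only integer values are $-2$, $0$ and $1$.
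\smallskip

\emph{Step 1: double poles.} Suppose that some $V$ has leading term $vz^{-2}$. If a tangent null line had $\ddot z\neq0$, nearby null lines would meet $\Sigma$ in two points at small distance $\delta$. The figure-eight period would be of exact order $\delta^{-3}$, contradicting Lemma~\ref{lem:period}. So $\Sigma$ is totally umbilic. By \ref{F:umb} and Lemmas~\ref{lem:eigen} and~\ref{lem:algebra}, it is a mirror.

Choose a chart in which $\sigma=z$ is a Cartesian coordinate. The trajectories of $V_0=z^{-2}$ include small circles $z=\delta\sin\theta$ orthogonal to $\Sigma$, and on them $dt=z^2d\theta/\sin\theta$. As $\delta\to0$, the figure-eight period of $V$ around $\theta=0$ and $\theta=\pi$ tends to $4\pi i\,v$. Hence $v$ is constant on $\Sigma$, by Lemma~\ref{lem:period}. So a leading double pole can be removed by subtracting a multiple of $\sigma^{-2}$.

It remains to prove that the local monodromy is trivial. Suppose that it is not.
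\smallskip

\emph{Step 2: a special potential.} If there is an eigenvalue other than $1$, take an eigenvector $V_1=z^sv$, with $s>-1$ not an integer. The corresponding functions $W_1$ in \eqref{eq:BD} can be chosen to be $z^s$ times a holomorphic function.

Otherwise $\V$ contains some $V_1\log z+V_2$, with $V_1,V_2$ meromorphic and $0\neq V_1\in\V$. If $V_1$ had a pole, $z^{-2}\log z$ would be a limit of $\V$. This function has a non-degenerate critical point, which Lemma~\ref{lem:free} forbids. So $V_1=z^sv$ with $s\in\{0,1\}$. By Step~1 we may assume $V_2$ holomorphic. Let $K\,dz=\mu\,dz$ on $\Sigma$. For the potential $V=V_1\log z+V_2$, the closed form $K\,dV+V\rho-d(W_1\log z)$ has a simple pole with residue $\mu V_1-W_1$. Hence $\mu V_1-W_1$ is constant on $\Sigma$.
\smallskip

\emph{Step 3: a common eigenvector.} Since $s>-1$, the equation $|dS|^2=V_1$ has a formal solution $S=z^{s/2+1}(S_0+S_1z+\dots)$, found term by term. Choose formal power series $y^1,\dots,y^{n-1}$ that are constant along $\nabla S$ and restrict to coordinates on $\Sigma$. Then $V_1dx^2=dS^2+h_{ab}dy^ady^b$. The integral of $K$ is given by a Killing tensor of this metric, with components
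\[
 \alpha=K(dS,dS)-W_1,\qquad \beta^a=K(dS,dy^a).
\]
The Killing equation includes
\[
 \partial_S\alpha=0,\qquad 2\,\partial_S\beta^a=-h^{ab}\partial_b\alpha .
\]
A series in $z$ that does not depend on $S$ vanishes if its exponents are not integers. If it is a power series, it is determined by its restriction to $\Sigma$. By Step~2, $\alpha$ is therefore constant, and so $\partial_S\beta^a=0$.

Now $\beta^a$ is $z^{s/2}$ times a power series, so it vanishes if $s\neq0$. If $s=0$, it vanishes on $\Sigma$ by Lemma~\ref{lem:eigen}, hence identically. Thus $dS$ is an eigenvector of every $K$, and $dS\otimes dS$ commutes with $\K$. The commutant is defined by linear equations with rational coefficients, so this contradicts Lemma~\ref{lem:irr}.
\end{proof}

\subsection{Real points of null hypersurfaces}

Let $Y$ be a non-degenerate submanifold of codimension $k\geq2$. We write $y\in\C^k$ for normal coordinates and $r^2=|y|^2$ for the squared distance from $Y$. The hypersurface $r^2=0$ is swept out by the null normals of $Y$. It has two smooth branches if $k=2$.

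Suppose that an irreducible germ of a null hypersurface contains $Y$. At a general point of $Y$ its multiplicity is locally constant, so its tangent cone is $TY\times C$ with $C\subset\C^k$. If $C\subset\{|y|^2=0\}$, then by \ref{F:cone} the null normals in $C$ are limits of generators. The germ is then a branch of $r^2=0$. For $k=2$ the condition on $C$ is automatic, again by \ref{F:cone}.

\begin{lem}\label{lem:real}
An irreducible null hypersurface $\Sigma\subset Q$ has real points. Let $Y$ be the smooth part of maximal dimension of $\Sigma\cap S^n$. Then $Y$ has codimension $k\geq2$, and $\Sigma\cup\bar\Sigma=\{r^2=0\}$ near a general point of $Y$. In particular, if $k=n$, then $\Sigma$ is a cone with real vertex.
\end{lem}
\begin{proof}
Take a real chart whose point at infinity is not on $\Sigma$. Fix $a\in\R^n$, $0<\theta<1$ and $\delta>0$, and minimise on $\Sigma$ the proper function
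\[
 \psi(x)=|\mathrm{Im}\,x|+\theta\sqrt{|\mathrm{Re}\,x-a|^2+\delta^2}.
\]
Suppose that the minimum is at a non-real point. Then $d\psi\geq0$ on the tangent cone, which is invariant under $\C^*$. So the tangent cone is the hyperplane $\ker\partial\psi$, and $\partial\psi$ is null by \ref{F:cone}. But $2\partial\psi=e_1-ie_2$ with real vectors $|e_1|<1=|e_2|$, which is not null.

So the minimum is at a real point. Letting $\theta\to1$ and $\delta\to0$, with $a=\mathrm{Re}\,x$, we obtain
\[
 |\mathrm{Im}\,x|\geq\mathrm{dist}(\mathrm{Re}\,x,\Sigma\cap\R^n)\qquad\text{for }x\in\Sigma .
\]
By \ref{F:cone}, $k\neq1$. On the cone $C$ of a branch at a general point of $Y$, the inequality gives $|\mathrm{Im}\,y|\geq|\mathrm{Re}\,y|$, that is, $\mathrm{Re}\sum y_i^2\leq0$. Since $C$ is invariant under $\C^*$, it lies in $\{|y|^2=0\}$. The preceding discussion now applies.
\end{proof}

\subsection{Coulomb hypersurfaces}

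Let $\Sigma$ be a null singular hypersurface. Near a general point choose an equation $u=0$ with $|du|^2\equiv0$. By Lemma~\ref{lem:eigen} we can add a multiple of the metric to $K$ so that $K\,du=u\,\xi$ for a holomorphic vector field $\xi$. Put $\lambda=\xi(u)|_\Sigma$.

We call $\Sigma$ a \emph{Coulomb} hypersurface if $\lambda\not\equiv0$ for some $K\in\K$, and \emph{neutral} otherwise. Neutrality means that all $K\in\K$, as functions on $\Or$, vanish to second order along the generators of $\Sigma$.

\begin{prop}\label{prop:coulomb}
Let $\Sigma$ be a Coulomb hypersurface.
\begin{enumerate}[label=(\roman*)]
\item Near a general point, each element of $\V$ is $V_0+u^{-1/2}v$ with $V_0,v$ holomorphic. Both summands lie in $\V$, and they are determined by $V_0|_\Sigma$ and $v|_\Sigma$, respectively.
\item Let $u$ be any local equation of $\Sigma$. Then $\nabla^2u=\kappa\,dx^2$ on $T\Sigma$ for some function $\kappa$. If $V_0\in\V$ is holomorphic and $0\neq u^{-1/2}v\in\V$, there is a constant $c$ with
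\begin{equation}\label{eq:coulomb}
 \kappa V_0+\tfrac12\nabla u\cdot\nabla V_0=c\,v^2\qquad\text{on }\Sigma .
\end{equation}
\item $\Sigma$ is a cone.
\end{enumerate}
\end{prop}
\begin{proof}
(i) Linearise the first equation of \eqref{eq:BD} at $p=\nabla u$ in a direction $w$. On $\Sigma$ we have $(\partial_wK)(\nabla u,\nabla u)=\lambda\,du(w)$ and $(\partial_{\nabla u}K)(\nabla u,w)=0$. Hence $\rho(\nabla u)=\lambda/2$ there.

Use coordinates $(u,t,y)$ with $\partial_t=\nabla u$, and put $D=u\partial_u$. The $du\wedge dt$ component of the compatibility equation, multiplied by $u$, reads
\[
 \lambda\,D(D+\tfrac12)V=u\,\mathcal DV .
\]
Here $\mathcal D$ is of order two in $D,\partial_t,\partial_y$ and has holomorphic coefficients. An exponential factor $e^q$ as in \ref{F:HTS} is impossible, since the two sides would be of orders $q^2V$ and at most $uq^2V$. So $\V$ is regular, and every leading exponent is $0$ or $-\frac12$. These roots are simple and do not differ by an integer, so there are no logarithms. The two summands are separated by the monodromy.

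(ii) Along a trajectory of $V_0$ tangent to $\Sigma$,
\[
 \ddot u=\nabla^2u(p,p)+\tfrac12\nabla u\cdot\nabla V_0 .
\]
Suppose that $\ddot u\neq0$. On nearby trajectories, the Pochhammer period of $u^{-1/2}v$ tends to a fixed non-zero multiple of $v/\sqrt{\ddot u}$. For $V_0=0$ this contradicts Lemma~\ref{lem:period}. So $\nabla^2u$ vanishes on the null vectors of $T\Sigma$, which gives $\kappa$. For general $V_0$ we have $|p|^2=V_0$, so $\ddot u$ is the left-hand side of \eqref{eq:coulomb}. Either it vanishes identically, or $v^2/\ddot u$ is constant by Lemma~\ref{lem:period}.

(iii) For $n\geq4$ this follows from (ii) and \ref{F:umb}. For $n=3$ it is part of Proposition~\ref{prop:3D} below, whose proof does not use (iii).
\end{proof}

\begin{lem}\label{lem:two}
Let $Y$ be non-degenerate of codimension two. If both branches of $r^2=0$ belong to Coulomb hypersurfaces, then $Y$ lies on a mirror.
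\end{lem}
\begin{proof}
Otherwise the branches $u=0$ and $w=0$ are the only singular hypersurfaces near a general point of $Y$. The local fundamental group is abelian. Each potential splits into four elements of $\V$,
\[
 V=f_{00}+u^{-1/2}f_{10}+w^{-1/2}f_{01}+(uw)^{-1/2}f_{11},
\]
with holomorphic $f_{ij}$. If $f_{11}\neq0$, the lowest homogeneous part of the last term is a limit of $\V$ with exponents $a,b\in-\frac12+\N$. This contradicts Lemma~\ref{lem:beta}.

Both branches are singular, so $\V$ contains non-zero elements $u^{-1/2}v$ and $V_0=w^{-1/2}f$ with $v,f$ holomorphic. Apply \eqref{eq:coulomb} along a generator of $u=0$, on which $w$ is a coordinate. By Proposition~\ref{prop:coulomb}(i), $V_0$ does not vanish identically there. So the left-hand side is a non-zero series in half-odd powers of $w$. The right-hand side is holomorphic, a contradiction.
\end{proof}

We call a Coulomb cone $\Sigma_\ell$ \emph{paired} if some scale is not orthogonal to $\ell$. By Lemma~\ref{lem:two}, two Coulomb cones with non-orthogonal vertices $\ell,\ell'$ are both paired, through a scale in $\la\ell,\ell'\ra$. Hence every non-real Coulomb cone is paired, through a scale in $\la\ell,\bar\ell\ra$. At most one Coulomb cone is unpaired, and its vertex is real.

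\begin{lem}\label{lem:paired}
Let $\Sigma_\ell$ be paired through $\sigma$, and let $B=\la\ell,\sigma\ra$. Then every $K\in\K$ has the form
\begin{equation}\label{eq:RL}
 K=R+L_BL_{\sigma\zeta},\qquad \zeta\in B^\perp,
\end{equation}
with $R$ quadratic in $\mathfrak{so}(B^\perp)$, and $\zeta\neq0$ for some $K$. The potential $\Phi_B$ lies in $\V$ and spans the elements that are odd around $\Sigma_\ell$. The scale $\sigma$ is the only one not orthogonal to $\ell$, and both $\sigma$ and $B$ are real.
\end{lem}
\begin{proof}
Put $\ell$ at the origin and the other null direction of $B$ at infinity. If $\sigma$ is null, $K$ is a Euclidean Killing tensor, and \eqref{eq:RL} follows from Lemma~\ref{lem:algebra}(iii).

Otherwise the cone at infinity is the mirror image of $\Sigma_\ell$. Lemma~\ref{lem:algebra}, applied to both cones, gives $K=R+L_B\xi$ for a conformal Killing field $\xi$ with no component along $L_B$. Under the reflection in $\sigma$, the tensors $K$ and $R$ are even and $L_B$ is odd. So $\xi$ is odd, which means $\xi=L_{\sigma\zeta}$.

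In both cases $\zeta\neq0$ for some $K$, because the cone is not neutral. The potential $\Phi_B$ is compatible with $R$ by symmetry, and with $L_BL_{\sigma\zeta}$ by (d) in Section~\ref{sec:exist}.

For $u=|x|^2$, equation \eqref{eq:coulomb} reads
\begin{equation}\label{eq:cone}
 (2+x\cdot\nabla)V_0=c\,v^2\qquad\text{on }|x|^2=0 .
\end{equation}
For $V_0=\sigma^{-2}$ the left-hand side is $2\sigma(0)\sigma^{-3}\neq0$. So $v|_\Sigma$ is unique up to a constant factor, and by Proposition~\ref{prop:coulomb}(i) the odd potentials form a line.

The function $\Phi_B$ determines $B$ and $\sigma$ through its singularities. So $\sigma$ is unique. It lies in $\la\ell,\bar\ell\ra$ if $\ell$ is not real. In either case $\bar\sigma$ is a scale not orthogonal to $\ell$, so $\sigma$ is real.
\end{proof}

\subsection{Neutral hypersurfaces}

\begin{prop}\label{prop:neutral}
There is at most one neutral singular hypersurface. It is a cone with real vertex.
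\end{prop}
\begin{proof}
\emph{Step 1: two cones.} Suppose that two neutral cones have non-orthogonal vertices, and put these at $0$ and $\infty$. By Lemma~\ref{lem:algebra}, every $K\in\K$ equals its part $K_2$. It is then a Killing tensor of the cylinder $|x|^{-2}dx^2=d\tau^2+g_{S^{n-1}}$, so $|x|^{-2}\in\V$.

The field $\partial_\tau$ acts on $\mathcal R_m(|x|^{-2})$ with integer eigenvalues, so the integrals are polynomial in $\tau$ and $e^{\pm\tau}$. A general real geodesic returns to the same point of $T^*S^{n-1}$ after a non-zero real shift of $\tau$. So the integrals are periodic in $\tau$, hence independent of it. At most $2n-3$ of them are independent, contradicting Lemma~\ref{lem:adm}.
\smallskip

It remains to exclude neutral hypersurfaces $\Sigma$ whose real locus $Y$, as in Lemma~\ref{lem:real}, has positive dimension. Choose $\Sigma$ with $\dim Y$ maximal. If $k=2$, then by Step~1 the submanifold $Y$ is not a sphere. By Proposition~\ref{prop:3D}, we then have $n\geq4$, and so $Y$ is not totally umbilic.

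Let $x_0\in Y$ be a general point. By Lemma~\ref{lem:real} and maximality, the only singular hypersurfaces through $x_0$ besides $r^2=0$ are mirrors and paired cones containing $Y$. Write $(x',y)$ for Fermi coordinates and $(p',p_y)$ for their momenta.
\smallskip

\emph{Step 2: all potentials are $O(r^{-2-\eta})$, for each $\eta>0$, in general normal directions.} By Lemma~\ref{lem:regular}, the potentials are sums of terms $r^d(\log r)^jf$ along the exceptional divisor over $Y$. Suppose that a leading exponent has $\mathrm{Re}\,d<-2$. Dilating at $x_0$, we obtain a non-zero finite-dimensional space of limits $V_*(y)$ of $\V$, homogeneous of degree $d$ and independent of $x'$.

The singular parts of the potentials along mirrors and paired cones are constant multiples of $\sigma^{-2}$ and $\Phi_B$. These are $O(r^{-2})$ and disappear in the limit. So the $V_*$ continue analytically throughout $\C^k\setminus\{|y|^2=0\}$. The fundamental group of this set is abelian, and we choose $V_*$ to be an eigenvector of the monodromy.

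We claim that $d$ is real and that $V_*$ is finitely valued on $\R^k\setminus\{0\}$.

If $k\geq3$, the latter set is simply connected. On a general plane, $V_*=\sum c_au^aw^b$ with $a\equiv b$ modulo $\Z$, since the loops around $u=0$ and $w=0$ are homotopic. If $d$ were not real, neither would $a$ and $b$ be. Lemma~\ref{lem:beta}, applied to lines nearly tangent to the cone, would give $V_*=0$.

If $k=2$, then $V_*=\sum c_au^aw^{d-a}$ in null coordinates $u$ and $w=\bar u$. Since $Y$ is real and not umbilic, there is a null vector in $T_{x_0}Y\otimes\C$ on which the $u$-component of the second fundamental form is non-zero. Follow the null lines in this direction through $x_0+\delta y_0$ for times $\sqrt\delta\,t$. After dilation, their normal coordinates converge to parabolas
\[
 u=u_0+\alpha t^2,\qquad w=w_0+\beta t^2,\qquad\alpha\neq0 .
\]
The function $w'=w-(\beta/\alpha)u$ is constant along them. For $|u|\ll|w'|$, re-expand $V_*=\sum c'_au^aw'^{\,d-a}$. The Pochhammer period around the two zeros of $u$ vanishes by Lemma~\ref{lem:period}. By \ref{F:Poch}, the term with exponent $a$ contributes a non-zero multiple of
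\[
 \frac{c'_a\,u_0^{a+1/2}\,w'^{\,d-a}}{\Gamma(-a)^2\,\Gamma(2a+2)} .
\]
Hence the exponents of $u$ lie in $\frac12\Z$. The same argument applies to $w$, and the claim follows.

The real and imaginary parts of $V_*$ are limits of $\V$ too. One of them has a non-zero extremum on the unit sphere of $\R^k$, or on a finite cover of it. Along the corresponding ray the gradient is radial and the potential is a multiple of $r^d$. Since $d<-2$ and $\dim Y\geq1$, this contradicts Lemma~\ref{lem:free}.
\smallskip

\emph{Step 3: leading terms vanish to high order.} Let $\Lambda\subset\Or$ be the set of generators of $\Sigma\cup\bar\Sigma$, that is, the null normals of $Y$. Each $K\in\K$ vanishes to second order along $\Lambda$. After adding a multiple of the metric, its mixed components are therefore $O(r)$ and its normal components are $O(r^2)$. The normal components of $\rho$ vanish on $Y$ by \eqref{eq:BD}.

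Take a general $V\in\V$. By Step~2, $\partial_yW=O(r^{-1-\eta})$, so $W=O(r^{-\eta})$. The integrals $F_\epsilon=K(p,p)-\epsilon W$ of $\epsilon V$ are therefore uniformly bounded, as $\delta\to0$, in the region
\begin{equation}\label{eq:region}
 |y|\asymp\delta,\qquad p'=O(1),\qquad p_y=O(\delta^{-1}),\qquad |\epsilon|\leq\delta^\eta ,
\end{equation}
where $y/\delta$ stays in a small open set of general directions.

Let $G$ be a polynomial of degree $m$ in the integrals $F_1$. Suppose that on the zero locus it has degree $l=2m-2j$ in $p$, with leading term $G_l$. Then, on $|p|^2=\epsilon V$,
\[
 \epsilon^mG(F_\epsilon/\epsilon)=\epsilon^j(G_l+\epsilon\,G_{l-2}+\dots),
\]
and the left-hand side is bounded in \eqref{eq:region}.

Let $p$ be a null covector in \eqref{eq:region} with $\delta p$ near a given null normal. Choose a null covector $\nu$ with $\nu'=O(\delta)$ and $\la p,\nu\ra\asymp\delta^{-1}$. The curve $p+\epsilon V\nu/2\la p,\nu\ra$ lies on $|p|^2=\epsilon V$ and stays in \eqref{eq:region}. Cauchy's estimate in $\epsilon$ gives $G_l(x,p)=O(\delta^{-j\eta})$, that is,
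\[
 G_l(x,\delta p)=O(\delta^{\,l-j\eta}).
\]
Here $(x,\delta p)$ ranges over an open set of points at distance $\asymp\delta$ from the null normals. Since $\eta$ is arbitrary, $G_l$ vanishes to order $l$ along $\Lambda$.
\smallskip

\emph{Step 4: counting.} By Step~3 and the independence of the integrals, the polynomials on $\Or$ of degree $l\leq2m$ that vanish to order $l$ along $\Lambda$ span a space of dimension at least $\binom{m+2n-2}{m}$. Dilating at $x_0$ and passing to the limit in the Grassmannian, we obtain the same bound with $Y$ replaced by a sphere. For a sphere there is an orthogonal splitting $\VV=\VV_1\oplus\VV_2$, with $\dim\VV_1=k$, and $\Lambda$ consists of the $\nu\wedge X$ with null vectors $\nu\in\VV_1\otimes\C$ and $X\in\VV_2\otimes\C$.

A general point of $\Or$ is $(\nu+X')\wedge(\nu'+X)$, with $\nu,\nu'$ null in $\VV_1\otimes\C$ and $X,X'$ null in $\VV_2\otimes\C$. It lies on the surface
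\[
 (s\nu+tX')\wedge(t\nu'+sX),\qquad (s,t)\in\C^2,
\]
which is contained in $\Or$ and meets $\Lambda$ along $s=0$ and $t=0$. On this surface one of our polynomials of degree $l$ is a binary form of degree $2l$, divisible by $s^l$ and $t^l$. So it is a multiple of $(st)^l$.

All these polynomials are thus constant on the curves $st=1$, and they generate an algebra of transcendence degree at most $2n-3$. This contradicts \ref{F:growth}.
\end{proof}

\section{Null hypersurfaces in dimension three}\label{sec:3D}

For $n=3$, the only null lines tangent to a null hypersurface are its generators, so the umbilicity arguments give nothing. We use the bound $\dim\K\geq4$ instead. The proof relies only on Proposition~\ref{prop:mirror} and Lemmas~\ref{lem:real} and~\ref{lem:two}.

\begin{prop}\label{prop:3D}
For $n=3$, every null singular hypersurface is a cone.
\end{prop}
\begin{proof}
\emph{The neutral case.} The null lines of $Q^3$ form the contact manifold $\mathbb P^3$, on which the tensors $K$ are quartic forms. The generators of $\Sigma$ form a Legendrian curve $\Lambda$. A plane Legendrian curve is a line and corresponds to a cone, so we may suppose that $\Lambda$ is not planar.

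The curve $\Lambda$ is not a twisted cubic with $\Lambda=\bar\Lambda$. Otherwise its stabiliser would be a real form of $\mathfrak{sl}_2$ acting irreducibly on $\VV$, and such a representation has signature $(5,0)$ or $(3,2)$. So a general plane meets $\Lambda\cup\bar\Lambda$ in at least four points, and four of them are in general position.

All $K$ are singular along $\Lambda\cup\bar\Lambda$. The plane quartics singular at four such points form a space of dimension three. Restriction to the plane is injective on $\K$, since a cubic singular along $\Lambda$ vanishes on all secants of $\Lambda$, and these fill $\mathbb P^3$. Hence $\dim\K\leq3$, a contradiction.
\smallskip

\emph{The Coulomb case.} By Lemma~\ref{lem:real} we may assume that the real locus $Y$ is a curve, and we must show that it is a circle. By Lemma~\ref{lem:two} it lies on a mirror, hence also on the conjugate mirror. If these differ, we are done. So let $Y$ lie in a real sphere $S^2$, with complex coordinate $z$.

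By Lemma~\ref{lem:algebra}(i), each $K$ is determined by its restriction to $S^2$, which has the form
\[
 A(z)\,\partial_z^2+2B(z,\bar z)\,\partial_z\partial_{\bar z}+\overline{A(z)}\,\partial_{\bar z}^2 .
\]
Here $\deg A\leq4$, and $B$ is real of bidegree $(2,2)$. Along $Y$ the normal plane lies in the kernel of this tensor, by Lemma~\ref{lem:eigen}. So $A=f\dot z^2$ and $B=f|\dot z|^2$ on $Y$, for a real function~$f$.

Suppose that $Y$ is not a circle. If $A=0$, then $B$ vanishes on $Y$ and is unique up to a factor. So there are three polynomials $A_1,A_2,A_3$, independent over $\R$, for which $dz^2/A_i$ is real along $Y$. Their quotients are real on $Y$, so they are independent over $\C$ as well.

The map $[A_1:A_2:A_3]$ is either birational onto a plane curve or a double cover of a conic, and it sends $Y$ to real points. In the first case, complex conjugation lifts to an anti-holomorphic involution of the sphere that fixes $Y$. Then $Y$ is a circle.

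In the second case, after a M\"obius transformation, the $A_i$ span the quadratic polynomials in $w=z^2$. The image of $Y$ lies on a circle in the $w$-sphere. The quadratic differentials $dw^2/(wA)$, for $A$ in the real span of the $A_i$, are real along this circle. So their common poles $\{0,\infty\}$ are symmetric with respect to it. The circle therefore passes through $0$ and $\infty$, or it is centred at $0$. In both cases $Y$ is a circle.
\end{proof}

\section{Proofs of the classification theorems}\label{sec:proof}

By Section~\ref{sec:sing}, the singular hypersurfaces are the following:
\begin{itemize}
\item mirrors;
\item paired cones;
\item at most one unpaired Coulomb cone, with real vertex $\ell_0$;
\item at most one neutral cone, with real vertex $\ell_\infty$.
\end{itemize}
A null scale produces a pole along its cone, so it must be $\ell_\infty$. Every non-null scale is orthogonal to $\ell_\infty$, because the reflection preserves the neutral cone.

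\subsection{Proof of Theorem~\ref{thm:structure}}

Let $\Phi_1,\Phi_2,\dots$ be the distinct potentials $\Phi_B$ of the paired cones. Each spans a local subsystem. A loop around a paired cone acts on $\V$ as a reflection whose root is the corresponding $\Phi_j$. Mirrors have no monodromy.
\smallskip

\emph{Step 1: the monodromy is abelian.} Let $Z$ be a union of cones. The fundamental group of $Q\setminus Z$ is generated by that of a general null line. Indeed, the incidence variety of points and null lines has connected fibres over $Q$, and is generically a fibration over the space of lines. So the image of the group of the line is normal. It contains a loop around each component of $Z$, and $Q$ is simply connected. A null line meets each cone once. We thus obtain one generator for each cone, and the product of the generators is $1$.

If there is no paired cone, the group is therefore cyclic. Otherwise $\V$ embeds in the sum of the quotients $\V/\la\Phi_i:i\neq j\ra$, and it suffices to treat one quotient. Let $B$ and $\sigma$ belong to $\Phi_j$. Only the two cones with vertex in $B$ and the cones of $\ell_0$ and $\ell_\infty$ can have monodromy on the quotient.

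If $\sigma$ is null, then $\sigma=\ell_\infty$ and there is no $\ell_0$, so the group is cyclic.

If $\sigma$ is not null, choose the line near a general point of the intersection of the two cones of $B$. Their two generators are commuting reflections with the same root, so they are equal to one reflection $a$. The group is generated by $a$ and the involution $T$ of $\ell_0$, where $T=1$ if there is no $\ell_0$. Since $T$ fixes $\Phi_j$, the element $(aT)^2$ is unipotent.

Suppose that $(aT)^2\neq1$. Then the group is infinite dihedral, and $a'T'$ has infinite order for all conjugates $a'$ of $a$ and $T'$ of $T$. Now consider a general point where a cone of $B$ meets that of $\ell_0$. Neither of the other two cones passes through it, and the two smooth branches have some finite order of contact $m$. The local generators satisfy $(a'T')^m=(T'a')^m$, so $(a'T')^{2m}=1$. This contradiction shows that $a$ and $T$ commute.
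\smallskip

\emph{Step 2: removing the singular parts.} By Step~1, $\V=\bigoplus\C\Phi_j\oplus\V'$, where $\V'$ is unbranched along the paired cones. If $\ell_0$ exists, it has non-trivial monodromy on $\V'$. By the product relation, $\ell_\infty$ then exists too.

From a single-valued element of $\V'$, subtract its poles $a\sigma^{-2}$ along the mirrors. If there is no $\ell_\infty$, the remainder is a holomorphic function of negative degree on the whole null cone, hence zero. Otherwise it is entire in the chart with $\ell_\infty$ at infinity. By Lemma~\ref{lem:regular} it has moderate growth, so it is a polynomial.

Now take an element of $\V'$ that is odd around $\ell_0$, and put $\ell_0$ at the origin. All mirrors are hyperplanes through the origin. The coefficient of a pole along a mirror is locally constant, but changes sign around the cone. So it is zero. Hence the element is $P/|x|$, where $P$ is entire and again a polynomial.
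\smallskip

\emph{Step 3: the cone at infinity.} Suppose that $\V$ contains a non-zero polynomial or a non-zero $P/|x|$. We show that $\ell_\infty$ is a scale.

By Lemma~\ref{lem:algebra}, each $K$ is a Euclidean Killing tensor plus $(x\cdot p)(\xi\cdot p)$, where $\xi=\phi x$, and then $\rho=\xi$. We must show that $\phi=0$. We may assume that the potential is real. Let its part of highest degree be $|x|^df$, where $d\geq-1$ and $f$ is a function on the unit sphere with positive maximum. Put $e=d/2+1>0$. The terms of highest degree in \eqref{eq:BD} give $W=|x|^{d+2}\,\xi(f)/4e$ and, on the sphere,
\[
 R\,df+ef\xi=\frac1{4e}\,d(\xi(f)).
\]
At the maximum let $h\leq0$ be the Hessian of $f$. There the equation reads $ef\xi=h\xi/4e$, so $\xi=0$ at this point. Differentiating, we obtain
\[
 Rh+ef\phi=\frac1{4e}(h\phi-\phi h).
\]
Diagonalise $h$ and eliminate the symmetric matrix $R$ between the entries $ij$ and $ji$:
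\[
 \Bigl(ef(h_i+h_j)-\frac{(h_i-h_j)^2}{4e}\Bigr)\phi_{ij}=0 .
\]
The bracket is negative unless $h_i=h_j=0$, and in that case the preceding equation gives $\phi_{ij}=0$ directly. So $\phi=0$, and $\ell_\infty$ is a scale.

Since $\ell_\infty$ is not orthogonal to $\ell_0$, it follows that there is no unpaired cone. Finally, let $\V$ contain a real polynomial of degree $d\geq3$, with highest part $P_d$. Since also $1\in\V$, the function $cP_d-1$ is a limit of $\V$ for every constant $c$. This contradicts Lemma~\ref{lem:poly}. \qed

\subsection{Proof of Theorem~\ref{thm:class}}\label{sec:assemble}

\emph{Step 1: orthogonality.} Two distinct non-null scales are orthogonal. Otherwise the product of their reflections is a unipotent element, or a rotation through an angle outside $\pi\Z$, and it fixes $\K$. Rotations act on conformal Killing tensors of rank two with weights $0,\pm1,\pm2$. So in both cases $\K$ is fixed by the whole one-parameter group. Then there are infinitely many scales, which is impossible.

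A non-real scale and its conjugate, being orthogonal, span a Lorentzian plane. So there is at most one such pair, and there is none if $\ell_\infty$ exists.

Let $B$ be the plane of a paired cone $\Sigma_\ell$, with scale $\sigma$. By Lemma~\ref{lem:paired}, all other scales are orthogonal to $B$. Let $B'$ be the plane of another potential $\Phi_{B'}$. By the same lemma, $\ell\notin B'$. Suppose that a null vector $\ell'\in B'$ is not orthogonal to $\ell$. Then a general generator of $\Sigma_\ell$ meets $\Sigma_{\ell'}$ in a square-root branch point of $\Phi_{B'}$, away from the vertex.

Apply \eqref{eq:cone} with $V_0=\Phi_{B'}$. The right-hand side is a multiple of $\sigma^{-3}$ and is unbranched, so it vanishes. Then $\Phi_{B'}$ is homogeneous of degree $-2$ along the generator, and it cannot have such a branch point. Hence $\ell\perp B'$. If $\sigma$ is not null, $B$ is spanned by two Coulomb vertices, so $B\perp B'$. The scales of $B$ and $B'$ cannot both be null, since $\ell\not\perp\sigma$. By symmetry, $B\perp B'$ in all cases.
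\smallskip

\emph{Step 2: a free direction.} In \eqref{eq:RL}, the term $L_BL_{\sigma\zeta}$ is the part of $K$ that is odd under $-1$ on $B$. It is invariant under the reflections in the other non-null scales, so $\zeta$ is orthogonal to these scales.

Let $\ell'\perp B$ be the vertex of another singular cone. The odd part satisfies the eigenvector condition along this cone as well. In a chart centred at $\ell'$, its part of degree one is a multiple of $\la\zeta,\ell'\ra\,L_B\,(\sigma\cdot p)$. By Lemma~\ref{lem:algebra}(iii) it must have the form $(x\cdot p)(\zeta'\cdot p)$. Taking $x\perp B$ shows that $\zeta'=0$, so $\la\zeta,\ell'\ra=0$.

Thus $\zeta$ is orthogonal to all scales and all Coulomb planes. Recall that $\zeta\neq0$ for some~$K$.
\smallskip

\emph{Step 3: family} (I). Suppose that there is no null scale. The scales and Coulomb planes are then mutually orthogonal blocks. We fill up their complement with free lines, of which there is at least one if there is a Coulomb plane. By Theorem~\ref{thm:structure}, $V$ belongs to (I).

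The same holds if the null scale belongs to a Coulomb plane. For a polynomial $P\in\V$, equation \eqref{eq:cone} then says that $(2+x\cdot\nabla)P$ is constant on the cone. So $P$ is constant on the cone, and hence constant by Proposition~\ref{prop:coulomb}(i).
\smallskip

\emph{Step 4: family} (II). In the remaining case, $\ell_\infty$ is a scale orthogonal to all the other data. After a Euclidean motion, $\R^n$ is a sum of blocks and
\[
 V=P+\sum V_{B_i},
\]
where $P\in\V$ is a real polynomial of degree at most two.

The polynomial $P$ is even in each mirror coordinate $z$. Otherwise its odd part, together with $z^{-2}$, would give the limit $z+z^{-2}$, which Lemma~\ref{lem:free} excludes.

On a Coulomb plane with coordinates $(x,y)$ and $\sigma=y$, take $u=x\pm iy$ in \eqref{eq:coulomb}. Then $\kappa=0$ and $v^2$ is a multiple of $y^{-3}$. So the polynomial $\nabla u\cdot\nabla P$ vanishes on $u=0$. It follows that $P$ depends on this plane only through a multiple of $x^2+y^2$.

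After a rotation of the free directions,
\[
 P=c+\sum\omega_i|x_i|^2+(\text{a linear function of the free coordinates}).
\]
If all $\omega_i$ vanish, $V$ belongs to (II). If some but not all vanish, the quadratic part of $P$ is a limit of $\V$ that violates \eqref{eq:degrees}, with $d=2$.
\smallskip

\emph{Step 5: family} (III). Now let all $\omega_i\neq0$, and remove the linear terms by a translation. Write $\omega_i=-\nu_i^2$, where for the moment $\nu_i\in\R_+\cup i\R_+$.

Each $K\in\K$ is a Euclidean Killing tensor $K_0+K_1+K_2$. The summands of $V$ are homogeneous and lie in $\V$, so each $K_j$ is compatible with each of them. Let $G_j$ be the integral with leading term $K_j$ for the oscillator $P$ alone. It is even in $p$ and homogeneous of degree $2+j$ in $(x,p)$. So it is a combination of resonant monomials in the variables $p_\alpha\pm i\nu_\alpha x_\alpha$, where $\alpha$ runs through the Cartesian coordinates.

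The monomials of $G_0$ pair two equal frequencies. Those of $G_1$ involve three frequencies, one of which is the sum of the other two. In $G_2$, the terms of degree four in $p$ must cancel. So a quadruple of indices that occurs either consists of two pairs, or carries two resonant sign patterns that are not opposite. In the second case, subtracting the two resonances shows that the frequencies are equal in pairs. Hence each monomial of $G_2$ is a product of two resonant quadratic monomials.

Consider a Coulomb plane $B$. By Step~2, $\zeta=\zeta'+c'\ell_\infty$ with $\zeta'$ in the span of the free lines. The odd part $L_BL_{\sigma\zeta}$ of $K$ is compatible with $P$. Its part of degree one is $c'L_B(\sigma\cdot p)$, which involves a single frequency and admits no cubic resonance. So $c'=0$. Its part of degree two then shows that $\zeta'$ has the frequency of $B$. This is the first condition in (III).

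It also follows that $K_1$ is even under $-1$ on every block that is not free. So all the resonances occurring in $G_0$, $G_1$ and $G_2$ are consequences of the valid relations \eqref{eq:res}.

Let $(\nu_i')$ be any solution of these relations, and put $I=\sum(\nu_i'/\nu_i)H_i$. For the potential $P$ alone, $I$ commutes with all $G_j$. For the full potential, the bracket of $I$ with the integral of $K_j$ is therefore linear in $p$, and only the blocks $V_{B_i}$ contribute to it. Being an integral, it is a Euclidean Killing field. It is homogeneous of degree $j-3<0$ in $x$, so it vanishes.

Thus $I$ commutes with the Hamiltonian and all the integrals. By superintegrability, its Hamiltonian vector field is tangent to the trajectories. Hence all $\nu'_i/\nu_i$ are equal. So the relations determine $(\nu_i)$ up to a factor. In particular the frequencies have positive rational ratios, and $V$ belongs to (III). \qed

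\section{Applications and examples}\label{sec:ex}

\subsection{Geodesic flows}

\begin{cor}
The geodesic flow of a conformally flat Riemannian metric of dimension $n\geq3$ has $2n-1$ functionally independent quadratic integrals if and only if, locally on a dense open set, the metric is $V\,dx^2$ with $V$ in one of the families \textup{(I)--(III)}. Every such system is St\"ackel equivalent to a system on a space of constant curvature.
\end{cor}
\begin{proof}
The first statement is Theorems~\ref{thm:exist} and~\ref{thm:class}. The tensors constructed in Section~\ref{sec:exist} do not depend on the constant $c$ or on the coefficients of the blocks. So they are compatible with $\sigma^{-2}$ for some real $\sigma$. In (I) without Coulomb planes, regard a free line as centrifugal if necessary. Dividing the Hamiltonian by $\sigma^{-2}$ is the required St\"ackel transform.
\end{proof}

\subsection{Spaces of constant curvature}

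For a proper system on the space form $\sigma^{-2}dx^2$, the vector $\sigma$ is a scale. The proof in Section~\ref{sec:assemble} therefore makes it one of the distinguished vectors of the normal form. Conversely, the integrals of Section~\ref{sec:exist} are then proper, because the coefficient of $\sigma^{-2}$ is arbitrary. This gives the following statement.

\begin{cor}\label{cor:space.forms}
Let $n\geq3$. All statements are local, on a dense open set, and up to isometry.
\begin{enumerate}[label=(\roman*)]
\item A potential on Euclidean space $\R^n$ is second-order superintegrable if and only if it belongs to \textup{(II)} or \textup{(III)}, or has the form
\[
 c+\frac{\alpha}{|x|}+\sum V_{B_i},
\]
where $\R^n=\bigoplus B_i$ contains a free line.
\item For real non-null $\sigma$, a potential $U$ on the space form $\sigma^{-2}dx^2$ is second-order superintegrable if and only if $\sigma^{-2}U$ belongs to one of the families \textup{(I)--(III)}, with $\sigma$ the distinguished vector of a centrifugal line or of a Coulomb plane.
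\end{enumerate}
\end{cor}

\begin{ex}
For $n=3$ write $V_B=a/y^2+bx/(y^2\sqrt{x^2+y^2})$. Up to an additive constant, the Euclidean potentials without oscillator term are
\begin{gather*}
 \frac{a_1}{x^2}+\frac{a_2}{y^2}+\frac{a_3}{z^2},\qquad
 \frac{a_1}{x^2}+\frac{a_2}{y^2}+a_3z,\qquad
 \frac{a_1}{x^2}+\frac{a_2}{y^2}+\frac{a_3}{\sqrt{x^2+y^2+z^2}},\\
 V_B+\frac{a_3}{z^2},\qquad V_B+a_3z,\qquad V_B+\frac{a_3}{\sqrt{x^2+y^2+z^2}} .
\end{gather*}
Those with an oscillator term are
\begin{gather*}
 \omega(x^2+y^2+z^2)+\frac{a_1}{x^2}+\frac{a_2}{y^2}+\frac{a_3}{z^2},\qquad
 \omega(x^2+y^2+z^2)+V_B,\\
 \omega(x^2+y^2+4z^2)+\frac{a_1}{x^2}+\frac{a_2}{y^2},\qquad
 \omega(x^2+4y^2+4z^2)+\frac{a_1}{x^2}+\frac{a_2}{y^2},\\
 \omega(x^2+4y^2+16z^2)+\frac{a_1}{x^2},\qquad
 \omega(x^2+4y^2+9z^2).
\end{gather*}
This contains the five potentials of \cite{Eva}. We do not claim that the other entries are individually new; compare \cite{EM,MT}. What Corollary~\ref{cor:space.forms} adds is that there are no more.
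\end{ex}

\begin{ex}
The oscillator with Fibonacci frequencies $1,2,3,5,8,\dots$ is second-order superintegrable in every dimension. Its integrals are the $n$ partial energies, one integral of type (b) for the relation $2=2\cdot1$, and $n-2$ integrals of the form \eqref{eq:triple}. In contrast, the oscillator on $\R^3$ with frequencies $1,3,9$ is not second-order superintegrable, since none of the relations \eqref{eq:res} holds.
\end{ex}

\subsection{Abundant systems}

Abundant manifolds are conformally flat, so Theorems~\ref{thm:class} and~\ref{thm:structure} apply to the systems behind the abundant hypersurfaces of \cite{CV} with definite metric and $n\geq3$. In particular, their $(n+2)$-parameter potentials are among those described above. The same three families also contain all the degenerate conformally flat Riemannian systems, which lie outside that correspondence.

\end{document}
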